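\documentclass[11pt]{article}

\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\m{I}}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Peierls instability for the Holstein chain with weak coupling and arbitrary electron density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground states of the static Holstein chain, a system of fermions on $\Z$ coupled to a classical elastic field. Peierls and Fr\"ohlich predicted that, at any density $\rho$, the field is modulated with wavelength $1/\rho$ and opens a gap at the Fermi level. This is known at half filling. At other rational densities only local minima have been constructed, for couplings which tend to zero as the denominator grows. We prove the prediction for global minimisers, at weak coupling and at every density $\rho\in(0,1)$ other than $1/2$. The threshold on the coupling is locally uniform in $\rho$, and no Diophantine condition is needed. Recurrent ground states are periodic for rational $\rho$, and all ground states are quasi-periodic, with a possibly discontinuous hull function, for irrational $\rho$.
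\end{abstract}

\section{Introduction}\label{sec:1}

Consider, for a finite interval $\Lambda\subset\Z$ and a real field $v$, the energy
\begin{equation}\label{eq:energy}
E_{\Lambda,N}(v)=\sum_{i=1}^{N}e_i(v)+\frac1{2g}\sum_{x\in\Lambda}v_x^2 ,
\end{equation}
where $g>0$ is a small parameter and $e_1(v)\le e_2(v)\le\dots$ are the eigenvalues of the restriction to $\Lambda$ of the operator
\[
(h_v\psi)_x=-\psi_{x+1}-\psi_{x-1}+v_x\psi_x .
\]
This is the \emph{static Holstein model} \cite{H} for $N$ spinless electrons. The field $v$ describes the deformation of the molecules, and $g$ is the square of the electron--phonon coupling. Peierls \cite{P} and Fr\"ohlich \cite{F} argued that such a chain cannot be a metal at zero temperature. At density $\rho$ the minimising field should be a non-constant $1$-periodic function of $\rho x$, and it should open a gap at the Fermi level. Section \ref{sec:1.2} reviews the rigorous work on this prediction.

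To include irrational densities we work on the infinite chain. Given a chemical potential $\mu$, set $\Omega_\Lambda(v):=\min_N\,(E_{\Lambda,N}(v)-\mu N)$. For bounded $v$ and finitely supported $w$ define
\begin{equation}\label{eq:rel}
\cE(v;w):=\lim_{\Lambda\uparrow\Z}\big(\Omega_\Lambda(v+w)-\Omega_\Lambda(v)\big).
\end{equation}
A \emph{ground state} is a bounded field $v$ such that $\cE(v;w)\ge0$ for all finitely supported $w$. Its \emph{density} is the limit, as $|\Lambda|\to\infty$, of the number of eigenvalues below $\mu$ divided by $|\Lambda|$.

\subsection{Main results}\label{sec:1.1}

For $g=0$ the electrons fill part of the band $[-2,2]$, and $\mu=0$ corresponds to half filling. We make only the following assumption.

\begin{hyp}\label{hyp:1}
The chemical potential $\mu$ belongs to a fixed compact interval $\cI\subset(-2,2)\setminus\{0\}$.
\end{hyp}

The excluded value is the classical one: at half filling the ground states have period two \cite{KL,LM}. At other densities the closest result known to us is due to Benfatto, Gentile and Mastropietro \cite{BGM2}. For $\rho=P/Q$ they find stationary points which are local minima among the $Q$-periodic fields, provided $g$ is below a threshold which vanishes as $Q\to\infty$. The restriction comes from the divisors $\cos((2n+1)\pi\rho)-\cos\pi\rho$, which accumulate at zero when $\rho$ is irrational. To our knowledge, three questions have remained open at weak coupling away from half filling:
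\begin{itemize}
\itemsep0em
\item whether the \emph{global} minimisers have the predicted form, even for a single density;
\item whether the threshold on $g$ can be taken independent of $Q$;
\item whether the prediction holds at irrational densities.
\end{itemize}
We answer all three in the affirmative. For small $g$, let $p\in(0,\pi)$ be the solution close to $\arccos(-\mu/2)$ of
\[
\mu=-2\cos p-\frac{gp}{\pi},
\]
and set
\begin{equation}\label{eq:Delta}
\Delta:=\frac{8\sin^2p}{|\cos p|}\,\exp\Big(-\frac{4\pi\sin p}{g}\Big).
\end{equation}
In the two theorems the error terms refer to $g\to0$. They are uniform in $\mu\in\cI$, in the ground state and in $x\in\Z$.

\begin{thm}\label{thm:1}
Assume Hypothesis \ref{hyp:1}. There is $g_0>0$ such that, for $0<g<g_0$, ground states exist and every ground state $v$ has the following properties.
\begin{enumerate}
\itemsep0em
\item The point $\mu$ lies in a gap of the spectrum of $h_v$, whose endpoints are $\mu\pm\Delta(1+o(1))$.
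\item There are real numbers $\Theta_x$ such that
\[
v_x=-\frac{gp}{\pi}+2\Delta\big(\cos\Theta_x+o(1)\big),\qquad \Theta_{x+1}-\Theta_x=2p+o(\Delta).
\]
\end{enumerate}
\end{thm}

Theorem \ref{thm:1} describes the ground states on intervals of length $O(1/\Delta)$. The next result gives their long-range order. We call $v$ \emph{recurrent} if it is the pointwise limit of translates $v_{\cdot+x_n}$ with $|x_n|\to\infty$.

\begin{thm}\label{thm:2}
Assume Hypothesis \ref{hyp:1}. There is $g_0>0$ such that the following holds for $0<g<g_0$.
\begin{enumerate}
\itemsep0em
\item All ground states with chemical potential $\mu$ have the same density $\rho=\rho(\mu)$. It is continuous in $\mu$, and $\rho=p/\pi+o(\Delta)$.
\item If $\rho=P/Q$ in lowest terms, every ground state is asymptotic, at each end of the chain, to a ground state of minimal period $Q$. In particular such ground states exist, and there are no other recurrent ones.
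\item If $\rho$ is irrational, every ground state has the form $v_x=\bar v(\rho x)$, where $\bar v$ is a non-constant $1$-periodic function with left and right limits at every point.
\item Let $|\Lambda|\to\infty$ and $N/|\Lambda|\to\rho$, and let $v^{\Lambda}$ minimise \eqref{eq:energy}. Fix $r,a>0$. For all but $o(|\Lambda|)$ sites $x\in\Lambda$ there is a ground state $v$ of density $\rho$ with $|v^\Lambda_{x+j}-v_j|<a$ for $|j|\le r$.
\end{enumerate}
\end{thm}

By the first item, given a compact subset of $(0,1)\setminus\{1/2\}$, a single $g_0$ serves for all the densities in it: rational, Diophantine or Liouville. The function $\bar v$ in the third item is Riemann integrable, so the ground state has pure point diffraction, supported on the multiples of $2\pi\rho$.

Some comments delimit the statements.
\begin{enumerate}
\itemsep0em
\item Electrons with spin are covered by replacing $g$ with $2g$.
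\item We do not claim that $\bar v$ is continuous. The analogy with the Frenkel--Kontorova model \cite{AL} suggests that it is smooth for sufficiently non-resonant $\rho$ and may have jumps otherwise.
\item The threshold $g_0$ is not uniform as $\rho$ tends to $0$, $1/2$ or $1$.
\item We do not treat fields coupled to the bonds, nor the exact periodicity of minimisers on finite rings.
\end{enumerate}

Theorem \ref{thm:1} is proved in Section \ref{sec:2} and Theorem \ref{thm:2} in Section \ref{sec:3}.

The role of the gap as a lower bound on the divisors is suggested by the way Gentile and Vaia \cite{GV} dispense with Diophantine conditions for strongly damped forced oscillators. They keep in the propagator a term of the same order as the perturbation, so that each vertex compensates one divisor, whatever the frequency. Smallness is then recovered from the fact that consecutive divisors can hardly be resonant together. Here an analogue of the first mechanism is provided by the imaginary part of the spectral parameter, in \eqref{eq:neumann}, and later by the gap itself, in \eqref{eq:green}. Effects resembling the second appear in \eqref{eq:two} and in Lemma \ref{lem:avg}. In fact the Weyl functions of $h_v$ are the response solutions of a damped and rapidly forced Riccati equation, and they turn out to converge to a simple zero of the averaged vector field. Since a minimiser is not known in advance to be quasi-periodic, we work in position space and prove directly what we need.

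Two further ingredients deal with minimality. At imaginary energies the averaged equation has a Hermitian generator, and this gives a sharp pointwise lower bound on the energy (Lemma \ref{lem:rigid}). The energy needed to exchange pieces of two fields is expressed by cross-ratios of Weyl solutions, and this gives a non-crossing property (Lemma \ref{lem:cross}).

\subsection{Related results on the Peierls instability}\label{sec:1.2}

At half filling, Kennedy and Lieb \cite{KL} proved dimerisation for the chain with deformable bonds. See \cite{LN} for rings and electron repulsion, and \cite{GKS} for positive temperature. The half-filled Holstein model was treated by Lebowitz and Macris \cite{LM}. These proofs rely on particle--hole symmetry.

For a \emph{given} quasi-periodic field with Diophantine frequency, the electronic state was constructed in \cite{BGM1}. Mastropietro \cite{M} included an interaction between the electrons and found an incommensurate minimum of a truncated expansion of the energy. At strong coupling there are many metastable configurations, obtained by continuation from the limit without hopping \cite{AAR,BM}. Numerical evidence for a transition between smooth and discontinuous hull functions goes back to \cite{LA}.

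Some special Peierls models can be solved at all densities by finite-gap integration \cite{Be,BDK}, but \eqref{eq:energy} is not among them. The continuum limit met below is the chiral Gross--Neveu, or Bogoliubov--de Gennes, model. Its self-consistent solutions \cite{BD} and its amplitude and phase modes \cite{LRA} are well known in physics, as is the exponential law in \eqref{eq:Delta}.

The passage from a non-crossing property to ordered ground states is the classical argument of Aubry--Mather theory \cite{AL,Ba}. There the property follows from a twist condition, which is not available for the non-local energy \eqref{eq:energy}. For standard facts on Jacobi operators we refer to \cite{T}.

\section{Proof of Theorem \ref{thm:1}}\label{sec:2}

Throughout, $g$ is small. Unless otherwise stated, $C$ and $\nu\le1$ are positive constants depending only on $\cI$, which may change from line to line. Note that $\sin p$ and $|\cos p|$ are bounded away from zero. We set
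\[
c:=2\sin p,\qquad \e:=\Delta/c,\qquad u:=v+gp/\pi ,
\]
and use $u$ in place of $v$, also in the notation $\cE(u;w)$. Then $H_u:=h_v-\mu$ is given by $(H_u\psi)_x=-\psi_{x+1}-\psi_{x-1}+(2\cos p+u_x)\psi_x$.

Let $G_u(x,j;z)$ be the kernel of $(H_u-z)^{-1}$, let $G^0(x;z):=G_0(x,0;z)$, and let $\sigma_x$ be the spectral measure of $H_u$ at the site $x$. Define
\begin{equation}\label{eq:F}
\begin{split}
F(u)_x:={}&\frac{u_x}{g}-\frac1\pi\int_0^\infty\Re\big(G_u(x,x;\ii y)-G^0(0;\ii y)\big)\,dy\\
={}&\frac{v_x}{g}+\sigma_x((-\infty,0))+\frac12\sigma_x(\{0\}).
\end{split}
\end{equation}
The second equality holds because $\int_0^\infty \Re\,(e-\ii y)^{-1}dy=\frac\pi2\operatorname{sgn}e$, and because $\sigma_x((-\infty,0))=p/\pi$ for $u=0$. Brackets denote the $\ell^2(\Z)$ pairing.

\subsection{The size of the distortion}

\begin{lemma}\label{lem:basic}
The limit \eqref{eq:rel} exists. It is also the limit of $\Omega_{\Lambda_n}(v^n+w)-\Omega_{\Lambda_n}(v^n)$, computed at $\mu_n$, whenever $\Lambda_n$ exhausts $\Z$, $\mu_n\to\mu$ and $v^n\to v$ pointwise. With $d(z):=\det(1+w(H_u-z)^{-1})$,
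\begin{equation}\label{eq:E}
\begin{split}
\cE(u;w)&=\int_0^1\langle F(u+sw),w\rangle\,ds\\
&=\frac{\langle 2u+w,w\rangle}{2g}-\frac1\pi\int_0^\infty\Big(\log|d(\ii y)|-\Re G^0(0;\ii y)\sum_xw_x\Big)dy .
\end{split}
\end{equation}
Ground states exist, and the set of pairs $(\mu,v)$ with $v$ a ground state is closed under pointwise limits. Every ground state satisfies $-g\le v_x\le0$ and $|F(u)_x|\le\frac12\sigma_x(\{0\})$.
\end{lemma}

\begin{proof}
Let first $w$ be supported at one site $x$. In finite volume, the derivative of the electronic part of $\Omega_\Lambda$ with respect to $v_x$ is almost everywhere the mass of $(-\infty,0)$ for the spectral measure at $x$. These measures converge weakly, by strong resolvent convergence. The limit has an atom at $0$ for at most one value of $v_x$, since null vectors $\psi,\psi'$ for two different values satisfy $\psi_x\psi_x'=0$. Dominated convergence gives the limit and the first line of \eqref{eq:E}.

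The two lines of \eqref{eq:E} agree for every $w$, because $\partial_s\log\det(1+sw(H_u-z)^{-1})=\sum_xw_xG_{u+sw}(x,x;z)$. Fubini's theorem applies since $\int_0^\infty|\Re G_u(x,x;\ii y)|dy\le\pi/2$. As the determinant is multiplicative, a general $w$ is treated by changing one site at a time.

Minimisers of $\Omega_\Lambda$ take values in $[-g,0]$, so they have pointwise limits, and these are ground states. Closedness follows from the continuity just proved. Finally, varying $v_x$ in both directions in a ground state and using weak convergence of the spectral measures, we find $\sigma_x((-\infty,0))\le-v_x/g\le\sigma_x((-\infty,0])$.
\end{proof}

For $y>0$ the free propagator is
\[
G^0(x;\ii y)=\frac{\ii\,\ee^{\ii k|x|}}{2\sin k},\qquad 2\cos p-2\cos k=\ii y,\qquad \Im k>0 ,
\]
with $k=p+\ii y/c+O(y^2)$ for small $y$. Put $\hat y:=\min\{y,1\}$. Then $|G^0(x;\ii y)|\le C(1+y)^{-1}\ee^{-2\nu\hat y|x|}$, and so $\sum_x\ee^{\nu\hat y|x|}|G^0(x;\ii y)|\le C/y$. Hence the term of order $n$ in the expansion of $G_u(x,j;\ii y)$ in powers of $u$ is bounded by
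\begin{equation}\label{eq:neumann}
\frac{C}{1+y}\Big(\frac{C\|u\|_\infty}{y}\Big)^{n}\ee^{-\nu\hat y|x-j|}.
\end{equation}
We fix $C_1$ so that the ratio of this series is at most $1/2$ for $y\ge C_1\|u\|_\infty$. For $0<M\le1/2$ define
\[
\chi_M(x):=-\frac1\pi\int_M^\infty\Re\big(G^0(x;\ii y)^2\big)\,dy,\qquad L_Mw:=\frac wg-\chi_M*w .
\]
Then
\begin{equation}\label{eq:chi}
|\chi_M(x)|\le \frac{C\ee^{-\nu M|x|}}{1+|x|},\qquad \sum_x|x\,\chi_M(x)|\le \frac CM ,
\end{equation}
and for $M\ge C_1\|u\|_\infty$ we get from \eqref{eq:neumann}
\begin{equation}\label{eq:split}
F(u)_x=(L_Mu)_x-\frac1\pi\int_0^M\Re\big(G_u(x,x;\ii y)-G^0(0;\ii y)\big)dy+O\big(\|u\|_\infty^2/M\big).
\end{equation}

A function on $\Z$ will be regarded as a step function of $t=\e x$, and a smooth function of $t$ will be sampled at $t=\e x$. For $0\le\kappa\le1$ let $\|w\|_\kappa:=\sup_x\ee^{-\kappa\e|x|}|w_x|$. We write $\hat L_M(q)=1/g-\hat\chi_M(q)$ for the symbol of $L_M$.

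\begin{lemma}\label{lem:L}
There is a constant $Y_0$ with the following properties.
\begin{enumerate}
\itemsep0em
\item If $Y_0\Delta\le M\le1/2$ and $w$ is real and bounded, then $\|w\|_\kappa\le C\|L_Mw\|_\kappa/\log(M/\Delta)$.
\item Let $M=Y\Delta$ with $Y\ge Y_0$ fixed, and let $g\to0$. Then $2\pi c\,\hat L_M(q)\ge\log2Y-o(1)$ uniformly in $q$, and $2\pi c\,\hat L_M(\pm2p)\to\log 2Y$. For $\varphi\in C_c^\infty(\R)$ one has, in $L^1(\ee^{|t|}dt)$,
\[
gL_M\varphi\to\varphi,\qquad 2\pi c\,\ee^{-2\ii px}L_M(\ee^{2\ii px}\varphi)\to\tfrac12\log(4Y^2-\partial_t^2)\,\varphi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a convolution kernel write $[K]:=\sum_x\ee^{\e|x|}|K(x)|$. This bounds its operator norm for $\|\cdot\|_\kappa$. If $y\le1$,
\[
\big|G^0(x;\ii y)^2+c^{-2}\ee^{2\ii p|x|-2y|x|/c}\big|\le C(y+y^2|x|)\ee^{-\nu y|x|}.
\]
Therefore $\chi_M=K_++K_-+r$, where $[r]\le C$ and
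\[
K_\pm(x):=\ee^{\pm2\ii px}K(x),\qquad K(x):=\frac1{2\pi c^2}\int_M^1\ee^{-2y|x|/c}dy .
\]
We have $2\pi c\,[K]=\log(1/M)+O(1)$, and the difference $\nabla K$ satisfies $[\nabla K]\le C$. By \eqref{eq:Delta}, if $Y_0$ is large,
\[
1-g[K]\ge C^{-1}g\log(M/\Delta).
\]
The kernels $K_+$ and $K_-$ are resonant at different momenta, so their product loses only one logarithm. Indeed $K_+*K_-(x)=\ee^{2\ii px}\sum_jK(x-j)K(j)\ee^{-4\ii pj}$, and summation by parts gives
\begin{equation}\label{eq:two}
[K_+*K_-]\le \frac{C}{|\sin2p|}[\nabla K][K]\le \frac Cg .
\end{equation}
Let $f:=L_Mw$ and $a:=gK_+*w$. Then $w=a+\bar a+g(r*w+f)$. Convolving with $gK_+$ and using \eqref{eq:two} for the term $\bar a=gK_-*w$, we obtain $(1-g[K])\|a\|_\kappa\le Cg(\|w\|_\kappa+\|f\|_\kappa)$. Since $g\le C/\log(M/\Delta)$, it follows that $\|w\|_\kappa\le C(\|w\|_\kappa+\|f\|_\kappa)/\log(M/\Delta)$. This proves the first item.

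For the second, let $s=\sin k$ and $\tau=|\sin(q/2)|$. Summing a geometric series,
\[
\sum_xG^0(x;\ii y)^2\ee^{\ii qx}\,dy=\frac{\cos k\,dk}{\cos2k-\cos q}=\frac{ds}{2(\tau^2-s^2)},
\qquad\text{so}\qquad
\hat\chi_M(q)=\frac1{4\pi\tau}\log\Big|\frac{s_M+\tau}{s_M-\tau}\Big| ,
\]
where $s_M=\sin p+\ii Y\e\cos p+O(\e^2)$ is the value of $s$ at $y=M$. If $|\tau-\sin p|\ge g^2$, then $\hat\chi_M(q)=O(\log(1/g))$. Otherwise we use $|s_M-\tau|\ge|\Im s_M|$ and $2\pi c/g=\log(2c^2/(\Delta|\cos p|))$. In both cases the lower bound on $\hat L_M$ follows. The same formula gives, for fixed $\xi$,
\[
2\pi c\,\hat L_M(2p+\e\xi)\to\tfrac12\log(4Y^2+\xi^2),\qquad g\hat L_M(\e\xi)\to1 .
\]
By \eqref{eq:chi} both left-hand sides are $O(1+|\xi|)$, so Fourier inversion gives the two limits uniformly in $t$. Away from the support of $\varphi$, \eqref{eq:chi} gives a bound $O(\ee^{-2|t|})$ if $Y_0$ is large.
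\end{proof}

\begin{lemma}\label{lem:size}
Every ground state satisfies $\|u\|_\infty\le C\Delta$. Moreover $\|L_Mu\|_\infty\le CM$ for $C_1\|u\|_\infty\le M\le1/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, $\|u\|_\infty\le g$. For real $e\ne0$,
\[
\Big|\int_0^M\frac{e\,dy}{e^2+y^2}-\frac{Me}{e^2+M^2}\Big|\le \frac{CM^2}{e^2+M^2}.
\]
Hence $\int_0^M\Re G_u(x,x;\ii y)dy$ and $\sigma_x(\{0\})$ are both bounded by $CM|G_u(x,x;\ii M)|\le CM$. The second claim now follows from \eqref{eq:split} and Lemma \ref{lem:basic}. Take $M=C_1\|u\|_\infty$. Either $M\le Y_0\Delta$, or Lemma \ref{lem:L} gives $\|u\|_\infty\le C\|u\|_\infty/\log(M/\Delta)$. In both cases $M\le C\Delta$.
\end{proof}

\subsection{The averaged equation}

From now on we argue with sequences $(g,\mu,u)$ such that $g\to0$ and $\|u\|_\infty\le C_0\Delta$. Here $C_0\ge3$ is a constant exceeding by at least $1$ that of Lemma \ref{lem:size}, and we increase $Y_0$ so that $Y_0\ge C_1C_0$. We omit the index of the sequence, assume that $p$ converges, and pass freely to subsequences. The symbol $\wto$ denotes weak convergence in $L^2_{\rm loc}(\R,dt)$. Note that $\ee^{2\ii px}\wto0$ and $\ee^{4\ii px}\wto0$.

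We say that $u$ has \emph{profile} $A\in L^\infty(\R,\mathbb C)$ if
\[
u/\Delta\wto0,\qquad -\ii\,\ee^{-2\ii px}u/\Delta\wto A .
\]
Every sequence of ground states has a subsequence with a profile. Indeed, for $M=Y_0\Delta$ we have $gL_Mu/\Delta\to0$ uniformly by Lemma \ref{lem:size}, and testing with $\varphi$ gives $u/\Delta\wto0$ by Lemma \ref{lem:L}.

We describe a solution of the difference equation $H_u\psi=z\psi$ by the vectors $\Phi_x=(\alpha_x,\beta_x)$ such that $\psi_j=\alpha_x\ee^{\ii pj}+\beta_x\ee^{-\ii pj}$ for $j=x-1,x$. Thus $|\Phi_x|$ is comparable to $|\psi_{x-1}|+|\psi_x|$. With $z=\ii\Delta\eta$, variation of constants gives
\begin{equation}\label{eq:rec}
\Phi_{x+1}-\Phi_x=-\e\Big(\eta+\frac{\ii u_x}{\Delta}\Big)\begin{pmatrix}1&\ee^{-2\ii px}\\-\ee^{2\ii px}&-1\end{pmatrix}\Phi_x .
\end{equation}
For two solutions, $\Phi\wedge\Phi':=\alpha\beta'-\beta\alpha'$ does not depend on $x$.

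For $z$ outside the spectrum, let $\psi^\pm$ be the \emph{Weyl solutions}, which are square summable at $\pm\infty$. Set $m^-:=\alpha^-/\beta^-$ and $m^+:=\beta^+/\alpha^+$. If $\Im z>0$, the current $\Im(\bar\psi_{x-1}\psi_x)=(|\alpha_x|^2-|\beta_x|^2)\sin p$ is non-increasing in $x$, and therefore $|m^\pm|\le1$. One has
\begin{equation}\label{eq:weyl}
G_u(x,j;z)=\frac{\ii\,\psi^-_x\psi^+_j}{c\,\Phi^+\wedge\Phi^-}\quad(x\le j),\qquad
d(z)=\frac{\Phi^+\wedge\tilde\Phi^-}{\Phi^+\wedge\Phi^-}.
\end{equation}
In the second formula $\tilde\Phi^-$ is the solution for $u+w$ which equals $\Phi^-$ to the left of the support of $w$, and the numerator is computed to the right of the support. This formula follows from the first by changing one site at a time. The first formula also implies
\begin{equation}\label{eq:angle}
|\Phi^+_x|\,|\Phi^-_x|\le C\,|\Phi^+\wedge\Phi^-|\,\Big(1+\sup_{i,j}|G_u(i,j;z)|\Big).
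\end{equation}

\begin{lemma}\label{lem:avg}
Let $u$ have profile $A$, and let $\eta$ converge. Solutions of \eqref{eq:rec} with convergent initial data converge locally uniformly to solutions of
\begin{equation}\label{eq:dirac}
\dot\Phi=\begin{pmatrix}-\eta&A\\ \bar A&\eta\end{pmatrix}\Phi .
\end{equation}
For $\eta>0$, this equation has, up to a factor, exactly one non-zero solution $\Phi^-$ with $|\alpha|\le|\beta|$ on $\R$, and one $\Phi^+$ with $|\beta|\le|\alpha|$ on $\R$. The functions $m^\pm$ converge locally uniformly to the corresponding ratios. These depend continuously on $A$, for bounded weak convergence, and satisfy
\begin{equation}\label{eq:mbound}
\eta\,|m^\pm|\le C(1-|m^\pm|^2).
\end{equation}
\end{lemma}

\begin{proof}
By Gronwall's inequality the solutions of \eqref{eq:rec} are bounded and equicontinuous on compact sets. The coefficient of \eqref{eq:rec}, divided by $\e$, converges weakly to that of \eqref{eq:dirac}. This proves the first claim, and the existence of $\Phi^\pm$ as limits of Weyl solutions.

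For $\eta>0$ we have $\frac{d}{dt}(|\beta|^2-|\alpha|^2)=2\eta|\Phi|^2$. So a solution with $|\alpha|\le|\beta|$ is square integrable at $-\infty$, and the wedge product of two such solutions vanishes. Uniqueness and compactness give convergence and continuity. Finally, $m=m^-$ solves the Riccati equation
\begin{equation}\label{eq:ricc}
\dot m=A-2\eta m-\bar Am^2,\qquad\text{whence}\qquad \frac{d}{dt}|m|^2=2\Re(\bar mA)(1-|m|^2)-4\eta|m|^2 .
\end{equation}
If \eqref{eq:mbound} failed at some point, with $C=C_0$, then $m$ would leave the unit disc backwards in time. The argument for $m^+$ is symmetric.
\end{proof}

For real $\eta\ge0$ we write
\[
E:=\sqrt{1+\eta^2},\qquad \lambda:=E-\eta,\qquad\text{so that}\qquad \frac{2\lambda}{1+\lambda^2}=\frac1E,\quad \frac{1-\lambda^2}{1+\lambda^2}=\frac\eta E .
\]
If $A$ is a constant of modulus one, then $m^-=\lambda A$ and $m^+=-\lambda\bar A$.

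\begin{lemma}\label{lem:rigid}
The profile of a sequence of ground states is a constant of modulus one.
\end{lemma}

\begin{proof}
\emph{Step 1: a competitor.} Fix an interval $I=[t_-,t_+]$ with $|I|\ge\pi$, and a function $B(t)=B_0\ee^{\ii st}$ with $|B_0|=1$ and $|s|\le\pi/|I|$. Let $\tilde u=u+w$ be equal to $2\Delta\Re(\ii B\ee^{2\ii px})$ on $I$ and to $u$ elsewhere. Its profile $\tilde A$ is $B$ on $I$ and $A$ elsewhere. In this step the constants may depend on $I$.

Let $M=Y\Delta$ with $Y\ge Y_0$. We insert \eqref{eq:split} into \eqref{eq:E}, and use $\sum_x|w_x|=O(1)$ and $\Re G^0(0;\ii y)=O(y)$. This gives
\[
\cE(u;w)=\langle L_Mu,w\rangle+\tfrac12\langle L_Mw,w\rangle-\frac\Delta\pi\int_0^Y\log|d(\ii\Delta\eta)|\,d\eta+O(\Delta/Y)+o(\Delta).
\]
Let $u_I,\tilde u_I$ be the restrictions to $I$. By \eqref{eq:chi} the coupling between $I$ and its complement is $O(\Delta^2/M)$. So the first two terms equal
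\[
\tfrac12\langle L_M\tilde u_I,\tilde u_I\rangle-\tfrac12\langle L_Mu_I,u_I\rangle+O(\Delta/Y).
\]
Since $B\mathbf 1_I$ has bounded variation, \eqref{eq:chi} also gives $\langle L_M\tilde u_I,\tilde u_I\rangle=\hat L_M(2p)\langle\tilde u_I,\tilde u_I\rangle+O(\Delta/Y)$, and $\langle\tilde u_I,\tilde u_I\rangle=c\Delta(2|I|+o(1))$. On the other hand, $\langle u_I,u_I\rangle\ge c\Delta(2\int_I|A|^2-o(1))$ by Bessel's inequality, and $\hat L_M$ is bounded below by Lemma \ref{lem:L}.

By \eqref{eq:weyl} and Lemma \ref{lem:avg}, $d(\ii\Delta\eta)$ converges, for each $\eta>0$, to the ratio $d_\infty(\eta)$ formed with the solutions of \eqref{eq:dirac}. For $0<y\le M$ we have
\[
\Big|\frac1{e-\ii y}-\frac1{e-\ii M}\Big|\le\frac{M^2}{y(e^2+M^2)} .
\]
Together with \eqref{eq:neumann} at $y=M$, this yields $|G_{\tilde u}(i,j;\ii\Delta\eta)|\le CY/\eta$. By \eqref{eq:angle} and Gronwall's inequality, $|d(\ii\Delta\eta)|\ge\eta/C_Y$ for $\eta\le Y$. Hence Fatou's lemma applies, and $\cE(u;w)\ge0$ implies
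\begin{equation}\label{eq:comp}
\frac{\log2Y}{2}\int_I(|A|^2-1)\,dt+\int_0^Y\log|d_\infty(\eta)|\,d\eta\le O(1/Y).
\end{equation}

\emph{Step 2: a lower bound on $d_\infty$.} Normalise $|\Phi^-(t_-)|=|\Phi^+(t_+)|=1$. For $\eta>0$ the matrix in \eqref{eq:dirac} is Hermitian. Its eigenvalues are $\pm E_A$, with $E_A:=\sqrt{\eta^2+|A|^2}$, and its top eigenvector is $(m_A,1)$, with $m_A:=A/(E_A+\eta)$. Therefore
\[
\frac d{dt}\log|\Phi^-|=E_A-\m D,\qquad \m D:=\frac{2E_A\,|m^--m_A|^2}{(1+|m^-|^2)(1+|m_A|^2)}\ge\frac\eta2|m^--m_A|^2 .
\]
Thus the denominator of $d_\infty$ has modulus at most $\exp\int_I(E_A-\m D)\,dt$.

The numerator can be computed. Let $\eta_s:=\eta+\ii s/2$, $E_s:=\sqrt{1+\eta_s^2}$ and $\lambda_s:=E_s-\eta_s$. On $I$ the function $\tilde\beta+\lambda_s\bar B\tilde\alpha$ is a multiple of $\ee^{(E_s-\ii s/2)t}$. Writing $\tilde m=\tilde\alpha/\tilde\beta$, we find that the numerator has modulus $\m B\,\ee^{|I|\Re E_s}$, where
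\[
\m B:=\frac{|1+\lambda_s\bar B(t_-)m^-(t_-)|\;|1-m^+(t_+)\tilde m(t_+)|}{|1+\lambda_s\bar B(t_+)\tilde m(t_+)|\,\sqrt{(1+|m^-(t_-)|^2)(1+|m^+(t_+)|^2)}} .
\]
The bound \eqref{eq:mbound} applies to $m^\pm$ and $\tilde m$. It also applies to $\lambda_sB$, which solves \eqref{eq:ricc} with $B$ in place of $A$ and lies in the unit disc. Hence $|\log\m B|\le C\log(1+\eta^{-2})$, with $C$ independent of $I$. Moreover $\Re E_s=E+O(s^2/E^3)$ and
\[
\lim_{Y\to\infty}\Big(\frac{\log2Y}2(r^2-1)-\int_0^Y\big(\sqrt{\eta^2+r^2}-E\big)d\eta\Big)=V(r):=\frac{r^2}2\log r-\frac{r^2-1}4 ,
\]
uniformly for bounded $r\ge0$. The function $V$ is positive except at $r=1$. Letting $Y\to\infty$ in \eqref{eq:comp}, we obtain, with $C$ independent of $I$,
\begin{equation}\label{eq:excess}
\int_I\Big(V(|A|)+\int_0^\infty\m D\,d\eta\Big)dt\le\frac C{|I|}-\int_0^\infty\log\m B\,d\eta .
\end{equation}

\emph{Step 3: conclusion.} The right-hand side of \eqref{eq:excess} is bounded, so the left-hand side is finite for $I=\R$. Fix $\eta>0$ with $\int_\R\m D\,dt<\infty$. Then $m^--m_A\in L^2(\R)$. The Riccati field vanishes at $m_A$, so $\dot m^-\in L^2(\R)$ as well. Also, $A=2\eta m_A/(1-|m_A|^2)$ is a Lipschitz function of $m_A$ on the relevant range. Thus there are sequences $t_\pm\to\pm\infty$ along which $A(t_\pm+\cdot)$ converges in $L^2_{\rm loc}$ to constants $B_\pm$. These have modulus one because $V(|A|)$ is integrable.

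Choose $B$ with $B(t_\pm)=B_\pm$. By the continuity statement of Lemma \ref{lem:avg}, for every $\eta>0$,
\[
m^-(t_-)\to\lambda B_-,\qquad \tilde m(t_+)\to\lambda B_+,\qquad m^+(t_+)\to-\lambda\bar B_+ .
\]
So $\m B\to1$, and the right-hand side of \eqref{eq:excess} tends to zero by dominated convergence. Hence $|A|=1$ and $\m D=0$ almost everywhere. This gives $m^-=m_A$ and $\dot m^-=0$, so $A$ is constant.
\end{proof}

\subsection{The gap}

We call a sequence $u$ \emph{flat} if, after any sequence of translations, every subsequence has a further subsequence whose profile is a constant of modulus one. By Lemma \ref{lem:rigid}, sequences of ground states are flat. For a constant profile $A$ we write $\omega_x:=\ii A\ee^{2\ii px}$.

\begin{lemma}\label{lem:gap}
Let $u$ be flat. Eventually along the sequence, $0$ lies in a gap of $H_u$ with endpoints $\pm\Delta(1+o(1))$, and for all $y\ge0$
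\begin{equation}\label{eq:green}
|G_u(x,j;\ii y)|\le\frac C{1+y}\,\ee^{-\nu(\e+\hat y)|x-j|}.
\end{equation}
If $u$ has profile $A$ and $\eta\ge0$, then $m^-\to\lambda A$ and $m^+\to-\lambda\bar A$, and for $x\le j$
\begin{equation}\label{eq:Glim}
G_u(x,j;\ii\Delta\eta)=\frac{\ii\,(\lambda A\ee^{\ii px}+\ee^{-\ii px})(\ee^{\ii pj}-\lambda\bar A\ee^{-\ii pj})}{c\,(1+\lambda^2)}\,\ee^{-E\e|x-j|}+o(1),
\end{equation}
uniformly for bounded $\e x$ and $\e j$.
\end{lemma}

\begin{proof}
Let $\eta$ range over a compact set of complex numbers which avoids $\{\ii e:e\in\R,\ |e|\ge1\}$. For constant $A$ of modulus one, the matrix in \eqref{eq:dirac} has eigenvalues $\pm\sqrt{1+\eta^2}$, with non-zero real part. So there is $\ell>0$ such that all its solutions satisfy $\max_\pm|\Phi(\pm\ell)|\ge3|\Phi(0)|$. By flatness and Lemma \ref{lem:avg}, eventually
\[
\max_\pm|\Phi_{x\pm n}|\ge2|\Phi_x|,\qquad n:=\lfloor\ell/\e\rfloor ,
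\]
for all $x$, all such $\eta$ and all solutions of \eqref{eq:rec}.

A solution which doubles once towards the right keeps doubling. Hence $|\Phi^+_{x-n}|\ge2|\Phi^+_x|$ for all $x$, and likewise $|\Phi^-_{x+n}|\ge2|\Phi^-_x|$. It follows that any limits of $\Phi^+$ and $\Phi^-$, after translation and normalisation, are the decaying and the growing exponential solution of \eqref{eq:dirac}. In particular the angle between $\Phi_x^+$ and $\Phi_x^-$ is bounded away from zero.

By \eqref{eq:weyl}, $|G_u(x,j;\ii\Delta\eta)|\le C\ee^{-\nu\e|x-j|}$ for $\Re\eta>0$ in the compact set, with constants depending on the set. So the resolvent stays bounded up to $[-a\Delta,a\Delta]$ for any $a<1$, and this interval contains no spectrum. Taking $\eta\in[0,Y_0]$, and using \eqref{eq:neumann} for larger $\eta$, we get \eqref{eq:green}. The identification of the limits gives the statement on $m^\pm$, and \eqref{eq:Glim} then follows from \eqref{eq:weyl}.

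Finally, for real $|e|>1$ and $z=\Delta e$, the solutions of \eqref{eq:dirac} are bounded above and below. Cutting off a solution of \eqref{eq:rec} smoothly on a fixed length $\ell$ in $t$ gives an approximate eigenvector with relative error $O(\Delta/\ell)$. Hence $\Delta e$ is at distance $o(\Delta)$ from the spectrum.
\end{proof}

In particular, by Lemma \ref{lem:basic}, ground states satisfy $F(u)=0$ for small $g$.

\begin{lemma}\label{lem:unif}
If a sequence of ground states has profile $A$, then $u/\Delta-2\Re\omega\to0$ locally uniformly in $t$.
\end{lemma}

\begin{proof}
Let $u_*:=2\Delta\Re\omega$ and $M=Y\Delta$. By \eqref{eq:Glim}, $\Re G_u(x,x;\ii\Delta\eta)=\Re\omega_x/(cE)+o(1)$. So \eqref{eq:split}, \eqref{eq:green} and $F(u)=0$ give
\[
\Big\|L_Mu-\frac{\operatorname{arsinh}Y}{2\pi c}\,u_*\Big\|_1\le \frac{C\Delta}Y+o(\Delta),
\]
where $\|\cdot\|_1$ is the weighted norm with $\kappa=1$. Also $2\pi c\,L_Mu_*=(\log2Y+o(1))u_*$, and $\operatorname{arsinh}Y-\log2Y=O(Y^{-2})$. By Lemma \ref{lem:L}, $\limsup\|u-u_*\|_1/\Delta\le C/Y$, and $Y$ is arbitrary.
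\end{proof}

Fix an even function $\phi\in C_c^\infty(\R)$ with integral one, and define
\begin{equation}\label{eq:Z}
Z_u(t):=\frac\e\Delta\sum_j\phi(\e j-t)\,\ee^{-2\ii pj}u_j .
\end{equation}
If $u$ has constant profile $A$, then $Z_u\to\ii A$ in $C^1_{\rm loc}$. Since translates of ground states are ground states, $|Z_u|=1+o(1)$ and $\dot Z_u=o(1)$, uniformly over all ground states and all $t$. We define the \emph{phase} of a ground state by
\[
\Theta_u(x):=2px+\arg Z_u(\e x),\qquad x\in\R ,
\]
with a continuous choice of the argument. It is defined up to a multiple of $2\pi$, and its derivative is $2p+o(\e)$. The translate $u_{\cdot+q}$ has phase $\Theta_u(\cdot+q)$.

Theorem \ref{thm:1} now follows with $\Theta_x=\Theta_u(x)$. Indeed, a failure of uniformity would produce, after translation, a sequence of ground states contradicting Lemma \ref{lem:gap} or Lemma \ref{lem:unif}.

\section{Proof of Theorem \ref{thm:2}}\label{sec:3}

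The main point is that the phases of two ground states meet at most once. The difference of two ground states may be arbitrarily small compared with the errors in Theorem \ref{thm:1}, so we need estimates which are linear in this difference. We fix a value of $\nu$ for which \eqref{eq:neumann} and \eqref{eq:green} hold, and set $\kappa:=\nu/2$. Sequences which are compared share the same $g$ and $\mu$.

\subsection{The linearised equation}

For flat sequences $u,u'$, the resolvent identity gives $F(u')-F(u)=\cH(u'-u)$, where
\[
(\cH w)_x:=\frac{w_x}{g}+\frac1\pi\int_0^\infty\sum_j\Re\big(G_{u'}(x,j;\ii y)G_u(x,j;\ii y)\big)w_j\,dy .
\]
For $M=Y\Delta$ with $Y\ge Y_0$, we write
\begin{equation}\label{eq:H}
\cH=L_M+T_M+R_M ,
\end{equation}
where $T_M$ is the contribution of $y\le M$ to the integral. By \eqref{eq:green}, the kernel of $T_M$ is bounded by $CY\e\,\ee^{-2\nu\e|x-j|}$. By \eqref{eq:neumann}, the norm of $R_M$ for $\|\cdot\|_\kappa$ and for $\|\cdot\|_{2\kappa}$ is at most $C\int_M^\infty\Delta y^{-2}dy=C/Y$.

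Let $J$ be the operator on functions of $t$ with symbol
\[
\hat J(\xi):=\int_0^\infty\frac{d\eta}{E\,(4E^2+\xi^2)} .
\]
It is the convolution with an even function bounded by $C\ee^{-2|t|}$, and $\hat J(0)=1/4$. In the strip $|\Im\xi|\le1$ the symbol is analytic, and $\Re\hat J(\xi)\ge C^{-1}(1+|\xi|)^{-4}$.

\begin{lemma}\label{lem:hess}
Let $u,u'$ be flat, with the same profile. Let $W$ be real, with $\|W\|_\kappa$ bounded, $W\wto0$ and $\bar\omega W\wto b=b_1+\ii b_2$. Then, for $\varphi=\varphi_1+\ii\varphi_2\in C_c^\infty(\R)$,
\begin{equation}\label{eq:hess}
\pi c\,\e\,\big\langle\cH W,\,2\Re(\varphi\omega)\big\rangle\to\int_\R\Big(b_1\,(4-\partial_t^2)J\varphi_1-b_2\,\partial_t^2J\varphi_2\Big)dt .
\end{equation}
If $b=0$, then $\|T_MW\|_{2\kappa}\to0$ for each fixed $Y$.
\end{lemma}

\begin{proof}
By \eqref{eq:Glim}, for $x\le j$ the product $G_{u'}G_u$ at $z=\ii\Delta\eta$ equals
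\[
-\frac{(\bar\omega_x-\lambda^2\omega_x-2\ii\lambda)(\omega_j-\lambda^2\bar\omega_j-2\ii\lambda)}{c^2(1+\lambda^2)^2}\,\ee^{-2E\e|x-j|}+o(1)
\]
on compact sets, and the tails are controlled by \eqref{eq:green}. If $b=0$, it follows that $T_MW\to0$ locally uniformly. As $\|T_MW\|_\kappa$ is bounded, this proves the last claim.

In general, $W$ times the first bracket converges weakly to $(1-\lambda^2)b_1+\ii(1+\lambda^2)b_2$, and $W$ times the second converges to the complex conjugate. The same holds for $2\Re(\varphi\omega)$, with $\varphi$ in place of $b$. Hence the contribution of $T_M$ to \eqref{eq:hess} tends to
\[
-\int_0^Yd\eta\iint\ee^{-2E|t-t'|}\Big(\frac{\eta^2}{E^2}\,b_1(t)\varphi_1(t')+b_2(t)\varphi_2(t')\Big)dt\,dt' .
\]
By Lemma \ref{lem:L}, that of $L_M$ tends to $\sum_{i=1,2}\int b_i\,\frac12\log(4Y^2-\partial_t^2)\varphi_i\,dt$. That of $R_M$ is $O(1/Y)$.

The Fourier transform of $\ee^{-2E|t|}$ is $4E/(4E^2+\xi^2)$. In the strip $|\Im\xi|\le1$, up to errors $O((1+|\xi|^2)/Y^2)$,
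\[
\tfrac12\log(4Y^2+\xi^2)-\int_0^Y\frac{4E\,d\eta}{4E^2+\xi^2}=\xi^2\hat J(\xi),\qquad
\int_0^Y\Big(1-\frac{\eta^2}{E^2}\Big)\frac{4E\,d\eta}{4E^2+\xi^2}=4\hat J(\xi).
\]
Since $|b(t)|\le C\ee^{|t|/2}$, we may let $Y\to\infty$, and we obtain \eqref{eq:hess}.
\end{proof}

\begin{lemma}\label{lem:diff}
Let $u\ne u'$ be sequences of ground states with the same profile. Set $w:=u'-u$ and $\delta:=\|w\|_\kappa/\Delta$. Then $\delta\to0$. Along a subsequence, $W:=w/(\Delta\delta)$ satisfies $W\wto0$ and $\bar\omega W\wto\ii b_2$, where $b_2$ is a real affine function of $t$, not identically zero.
\end{lemma}

\begin{proof}
Lemmas \ref{lem:size} and \ref{lem:unif} give $\delta\to0$. We have $\cH W=0$ and $\|W\|_\kappa=1$, so $\|L_MW\|_\kappa$ is bounded by \eqref{eq:H}. Testing $gL_MW$ as in Lemma \ref{lem:L} gives $W\wto0$.

Let $b$ be a weak limit of $\bar\omega W$. The right-hand side of \eqref{eq:hess} vanishes for all test functions. By density it also vanishes for smooth $\varphi$ whose derivatives are all $O(\ee^{-|t|})$. This class contains $J^{-1}\varphi_0$ for every $\varphi_0\in C_c^\infty$, by the properties of $\hat J$. Hence $\ddot b_1=4b_1$ and $\ddot b_2=0$. The growth bound on $b$ forces $b_1=0$.

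Suppose that $b_2\equiv0$. By Lemmas \ref{lem:L} and \ref{lem:hess},
\[
\|W\|_{2\kappa}\le C\|T_MW\|_{2\kappa}+\frac CY\|W\|_{2\kappa}=o(1)+\frac CY\|W\|_{2\kappa},
\]
so $\|W\|_{2\kappa}\to0$. Let $x_*$ be a site where the supremum defining $\|W\|_\kappa$ is attained. If $\e x_*$ is bounded along a subsequence, we have a contradiction.

Otherwise assume, say, that $\e x_*\to+\infty$. Then
\[
|w_{x_*+x}|\le|w_{x_*}|\,\ee^{\kappa\e|x|}\quad(x\in\Z),\qquad |w_{x_*+x}|\le|w_{x_*}|\,\ee^{\kappa\e x}\quad(-x_*\le x\le0).
\]
Move the origin to $x_*$. The difference of the two new profiles is constant and decays as $t\to-\infty$, so it is zero. The preceding argument therefore applies to $w/|w_{x_*}|$. Its affine limit decays as $t\to-\infty$, so it vanishes. Thus $w/|w_{x_*}|$ tends to zero at the new origin, where it has modulus one. This is again a contradiction.
\end{proof}

\subsection{Ordering of the ground states}

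\begin{lemma}\label{lem:cross}
Let $g$ be small enough, and let $u\ne u'$ be ground states with the same $\mu\in\cI$. There is at most one $x\in\R$ with $\Theta_{u'}(x)-\Theta_u(x)\in2\pi\Z$, and at such a point the derivative of $\Theta_{u'}-\Theta_u$ is not zero.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $g\to0$.

\emph{Step 1: the shape of a crossing.} Move the origin to the site nearest to a point where the phases meet. The two profiles then coincide, so Lemma \ref{lem:diff} applies. By \eqref{eq:Z}, $(Z_{u'}-Z_u)/\delta\to-Ab_2$ in $C^1_{\rm loc}$, while $Z_u\to\ii A$. Hence $\delta^{-1}\arg(Z_{u'}/Z_u)\to b_2$ in $C^1_{\rm loc}$. It follows that $b_2(t)=\gamma t$ with $\gamma\neq0$.

So the derivative of the phase difference does not vanish at the crossing, and there is no other crossing at bounded distance in $t$. Our counterexamples must therefore have two crossings, with nearest sites $x_0<x_1$ such that $\e(x_1-x_0)\to\infty$. Let $\delta_0$ and $\delta_1$ be the values of $\delta$ with the origin at $x_0$ and at $x_1$. We assume $\delta_1\le\delta_0$, the other case being symmetric.

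\emph{Step 2: exchanging the fields between the crossings.} Let $w=u'-u$ and $I=[x_0,x_1)$. We claim that
\begin{equation}\label{eq:swap}
\cE(u;w\mathbf 1_I)+\cE(u';-w\mathbf 1_I)\le C\Delta\delta_0^2 .
\end{equation}
Label by $ijk\in\{0,1\}^3$ the fields which agree with $u$ (label $0$) or with $u'$ (label $1$) to the left of $I$, on $I$, and to the right of $I$. All eight are flat, because $w=o(\Delta)$ near $x_0$ and $x_1$. Let $[ijk]$ be the wedge product of the Weyl solutions of the field $ijk$ at $z=\ii y$. These solutions are chosen equal to those of $u$ or $u'$ on the two outer half-lines.

In the sum \eqref{eq:swap} the terms of \eqref{eq:E} which do not contain $d$ cancel. By \eqref{eq:weyl}, what remains is $-\frac1\pi\int_0^\infty\log|X_0X_1|\,dy$, where
\[
X_0:=\frac{[010]\,[100]}{[000]\,[110]},\qquad X_1:=\frac{[110]\,[101]}{[100]\,[111]} .
\]
Each $X_i$ is a cross-ratio of two left Weyl solutions $\Phi^-,\Psi^-$ and two right Weyl solutions $\Phi^+,\Psi^+$, evaluated at $x_i$. We normalise them to have length one there. The Pl\"ucker identity gives
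\[
|X_i-1|=\frac{|\Phi^-\wedge\Psi^-|\;|\Phi^+\wedge\Psi^+|}{|\Phi^+\wedge\Phi^-|\;|\Psi^+\wedge\Psi^-|}.
\]
The denominator is bounded below, by \eqref{eq:angle} and \eqref{eq:green}.

Next, \eqref{eq:weyl} shows that a left solution with $|\Phi^-_x|=1$ satisfies $|\psi^-_j|\le C(|G(j,x-1)|+|G(j,x)|)$ for $j<x$. The same bound holds for right solutions and $j\ge x$. By the discrete Green formula, $\Phi^-\wedge\Psi^-$ is, up to a bounded factor, the sum over $j<x_i$ of the product of the two solutions times the difference of the two fields. This difference is at most $|w_j|\le\Delta\delta_i\ee^{\kappa\e|j-x_i|}$ in modulus. Using \eqref{eq:green}, and arguing in the same way on the right, we obtain
\[
|\Phi^\pm\wedge\Psi^\pm|\le\frac{C\Delta\delta_i}{\Delta+y}.
\]
So $|X_i-1|\le C\Delta^2\delta_i^2/(\Delta+y)^2$. Since $\delta_i\to0$, integration in $y$ proves \eqref{eq:swap}.

\emph{Step 3: rounding a corner.} Put the origin at $x_0$. Let $u^1:=u+w\mathbf 1_I$ and $r:=2\Delta\delta_0\Re(\ii\varphi\omega)$, with $\varphi\in C_c^\infty$ real. For any sequence of values $s\in[0,1]$, the sequence $u^1+sr$ is flat and has the same profile as $u$. Since $F(u)=0$, we have $F(u^1+sr)=\cH(w\mathbf 1_I+sr)$, where $\cH$ is formed with $u$ and $u^1+sr$. We apply Lemma \ref{lem:hess} with $b=\ii(\gamma\max\{t,0\}+s\varphi)$, and integrate in $s$ as in \eqref{eq:E}. This gives
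\[
\frac{\pi\,\cE(u^1;r)}{\Delta\delta_0^2}\to-\gamma\,(J\varphi)(0)+\frac12\int_\R\dot\varphi\,J\dot\varphi\,dt .
\]
Take $\varphi(t)=a\varphi_0(t/\ell)$ with $\varphi_0(0)=1$. As $\ell\to\infty$, the right-hand side tends to $-\gamma a/4$, which can be made as negative as we wish. By \eqref{eq:swap}, for suitable $a$ and $\ell$ we eventually have
\[
\cE(u;w\mathbf 1_I+r)+\cE(u';-w\mathbf 1_I)=\cE(u^1;r)+\cE(u;w\mathbf 1_I)+\cE(u';-w\mathbf 1_I)<0 .
\]
This is impossible, since $u$ and $u'$ are ground states.
\end{proof}

We now fix $g$ small and prove the four statements of Theorem \ref{thm:2}. Two consequences of Lemma \ref{lem:cross} will be used. A ground state is determined by its phase, and the difference of the phases of two ground states has oscillation at most $4\pi$. Recall also that the ground states form a compact set for pointwise convergence, on which $\ee^{\ii\Theta_u(x)}$ is continuous.

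\medskip
\noindent\emph{The density.} Comparing $u$ with its translates, we get $|\Theta_u(x+q)-\Theta_u(x)-\Theta_u(q)+\Theta_u(0)|\le4\pi$ for $q\in\Z$. Hence there is a number $\rho$ such that
\begin{equation}\label{eq:rot}
|\Theta_u(q)-\Theta_u(0)-2\pi\rho q|\le4\pi\qquad(q\in\Z).
\end{equation}
It is the same for all ground states with the given $\mu$, and $\rho=p/\pi+o(\Delta)$. If $\mu_n\to\mu$, the corresponding ground states converge along a subsequence, by Lemma \ref{lem:basic}. Then \eqref{eq:rot} gives $\limsup|\rho(\mu_n)-\rho(\mu)|\le4/q$ for every $q\ge1$. So $\rho$ is continuous.

To identify $\rho$ with the density, take the left Weyl solution at $z=0$ to be real. Then $\psi_x=2|\alpha_x|\cos(px+\arg\alpha_x)$ and $m^-_x=\ee^{2\ii\arg\alpha_x}$. By Lemma \ref{lem:gap}, $m^-_x=-\ii Z_u(\e x)+o(1)$ uniformly in $x$. Hence the angle $px+\arg\alpha_x$, lifted so that it increases by $p+o(1)\in(0,\pi)$ at each step, stays at bounded distance from $\Theta_u(x)/2$. So $\psi$ changes sign $\rho|\Lambda|+O(1)$ times in $\Lambda$. By Sturm's oscillation theorem \cite{T}, this is the number of eigenvalues below $\mu$, up to a bounded error.

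\medskip
\noindent\emph{Rational densities.} Let $\rho=P/Q$. The function $\Theta_u(x+Q)-\Theta_u(x)-2\pi P$ either vanishes identically or has at most one zero. So, for each $x$, the sequence $\Theta_u(x+nQ)-2\pi Pn$ is eventually monotone as $n\to+\infty$. It is bounded by \eqref{eq:rot}, and therefore it converges. Thus all limit points of $u_{\cdot+nQ}$ have the same phase, so they coincide, and the limit is a $Q$-periodic ground state. The same holds for $n\to-\infty$.

If a ground state has period $q$, then $q\rho\in\Z$ by \eqref{eq:rot}, so the period $Q$ is minimal. A recurrent ground state is a translate of one of its two limits, so it is periodic.

\medskip
\noindent\emph{Irrational densities.} For integers $q\ne0$ and $n$, the function $\Theta_u(x+q)-\Theta_u(x)-2\pi n$ has at most one zero, and it changes sign there. On a half-line it cannot have the sign opposite to that of $q\rho-n$, since summing along a progression of step $q$ would contradict \eqref{eq:rot}. So it has the sign of $q\rho-n$ everywhere.

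Consequently, if $q_i\rho-n_i$ is a monotone convergent sequence, the functions $\Theta_u(\cdot+q_i)-2\pi n_i$ converge monotonically. As before, $u_{\cdot+q_i}$ then converges, and in particular so does $v_{q_i}$. Thus the function $\bar v(q\rho-n):=v_q$, defined on a dense subgroup of $\R$, has left and right limits at every real point. We extend it to $\R$ by its right limits. It is not constant, by Theorem \ref{thm:1}.

\medskip
\noindent\emph{Finite chains.} Let $v$ be a ground state of density $\rho$. Removing a bond changes the energy by at most $2$, so $\Omega_\Lambda(v)\le\min\Omega_\Lambda+O(1)$. Since $v$ has $N+o(|\Lambda|)$ eigenvalues below $\mu$,
\begin{equation}\label{eq:fin}
\Omega_\Lambda(v^\Lambda)\le E_{\Lambda,N}(v^\Lambda)-\mu N\le E_{\Lambda,N}(v)-\mu N\le\min\Omega_\Lambda+o(|\Lambda|).
\end{equation}
The minimiser $v^\Lambda$ takes values in $[-g,0]$. The fields in $[-g,0]^\Z$ which are at distance at least $a$ on $[-r,r]$ from every ground state form a compact set, and each of them admits a $w$ with $\cE<0$. By Lemma \ref{lem:basic} and compactness, there are $R,a'>0$ with the following property. Each such field can be modified inside $[-R,R]$ so as to lower $\Omega_\Lambda$ by $a'$, for every $\Lambda\supset[-R,R]$ and whatever the values of the field outside $[-R,R]$.

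If the fourth statement failed on a positive fraction of the sites, we could perform a number of such modifications proportional to $|\Lambda|$, in disjoint windows. This would contradict \eqref{eq:fin}. The proof of Theorem \ref{thm:2} is complete.

\end{document}
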